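# Tensor decomposition from coordinate splitting: matrix-multiplication time and rank $C\cdot d^{3/2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the decomposition of a random overcomplete 3-tensor of dimension $d$ and rank $n$. Hopkins, Schramm, Shi, and Steurer (STOC 2016) gave a fast algorithm for $n\le d^{4/3}/\mathrm{polylog}\,d$. We improve both the best running time and the best polynomial-time rank obtained since.

For $n\le d^{3/2}/\mathrm{polylog}\,d$, we recover all components in the time needed to multiply a $d\times n$ matrix by an $n\times d^2$ matrix, up to logarithmic factors. This is $O(d^{3.521})$, for an input of size $d^3$. With the same matrix multiplication bounds, the fastest previous algorithm, due to Ding, d'Orsi, Liu, Steurer, and Tiegel (COLT 2022), takes time $O(d^{5.786})$.

For every constant $C$, we recover all components in polynomial time when $n\le C\cdot d^{3/2}$. Previous polynomial-time algorithms require $n\le d^{3/2}/\mathrm{polylog}\,d$. More generally, time $d^{O(w)}$ suffices for rank $\Omega(\sqrt w\,d^{3/2})$ whenever $w\le d^{1/200}$.

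## 1 Introduction

The sum-of-squares (SoS) method has given many of the best recovery guarantees for average-case problems, at the price of solving large semidefinite programs. Hopkins, Schramm, Shi, and Steurer [HSSS16] showed that several of these guarantees can be approached by fast spectral algorithms. For overcomplete tensor decomposition, their work and its successors leave two gaps. Algorithms that come close to rank $d^{3/2}$ take almost quadratic time or more. And all known polynomial-time algorithms, including SoS, stop short of $d^{3/2}$ by logarithmic factors.

We address both gaps by cutting the coordinates into disjoint blocks and using a different block for each tensor contraction. This makes the errors of different contractions independent, so that long computations can be analyzed by second moments.

### 1.1 Decomposition in matrix-multiplication time

The problem is the following.

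**Problem 1.1** (Random tensor decomposition with dimension $d$, rank $n$, and error $\eta$). Draw $a_1,\dots,a_n$ independently from $\mathcal N(0,\frac1d\mathrm{Id}_d)$. The input is $n$ and $\mathbf T=\sum_i a_i^{\otimes3}$.

- *Single component:* find a unit vector within distance $\eta$ of some $a_i$.
- *All components:* find unit vectors $b_1,\dots,b_n$ such that, after reordering, $\|b_i-a_i\|\le\eta$ for all $i$.

Ge and Ma [GM15] reached rank $d^{3/2}/\mathrm{polylog}\,d$ in quasi-polynomial time, and Ma, Shi, and Steurer [MSS16] reached it in polynomial time. Both use SoS. The spectral algorithm of [HSSS16] handles rank $d^{4/3}/\mathrm{polylog}\,d$, with correlation $1-\tilde O(n^{3/2}/d^2)$. Ding et al. [DdLST22] gave a slower spectral algorithm for rank $d^{3/2}/\mathrm{polylog}\,d$, with error $\tilde O(\sqrt n/d)$.

**Our results.** Let $\mathrm{MM}(k)$ be the cost of a matrix product whose three dimensions are $d$, $d^2$ and $k$, in the worst order. Assembling $\mathbf T$ from known components is such a product with $k=n$.

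**Theorem 1.2** (Fast decomposition). *For $d\le n\le d^{3/2}/\log^{52}d$, there are randomized algorithms that solve Problem 1.1 with error $\tilde O(\sqrt n/d)$ and probability $1-o(1)$. They take time $\tilde O(\mathrm{MM}(d))$ for a single component and $\tilde O(\mathrm{MM}(n))$ for all components.*

Uznański [Uzn26, Theorem 1.1], extending [Ope26], shows that for $a\ge b\ge c>\frac{ab}{a+b}$ a product with dimensions $d^a,d^b,d^c$ has exponent at most
$$\tfrac{a+b+c}2+\tfrac14\left(\tfrac{ab}c+\tfrac{ac}b+\tfrac{bc}a\right).$$
Hence $\mathrm{MM}(d)\le d^{25/8+o(1)}$ and $\mathrm{MM}(d^{3/2})\le d^{169/48+o(1)}$. The improvement does not depend on these bounds: with schoolbook multiplication our time is $\tilde O(nd^3)\le\tilde O(d^{4.5})$. Section 4 contains the proof.

**Table 1.** Algorithms for random 3-tensors. Every numerical exponent is evaluated at the largest rank using [Uzn26], omitting $o(1)$.

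| Reference | Largest $n$ | One component | All components |
|---|---|---|---|
| [HSSS16] | $d^{4/3}/\mathrm{polylog}\,d$ | $d^{3.125}$ | $d^{4.459}$ |
| [MSS16] | $d^{3/2}/\mathrm{polylog}\,d$ | poly | poly |
| [DdLST22] | $d^{3/2}/\mathrm{polylog}\,d$ | $d^{5.786}$ | $d^{5.786}$ |
| [JMX26], $\pm1$ components | $\sqrt w\,d^{3/2}/\mathrm{polylog}\,d$ | $d^{\tilde O(w)}$ | $d^{\tilde O(w)}$ |
| **Theorem 1.2** | $d^{3/2}/\mathrm{polylog}\,d$ | $d^{3.125}$ | $d^{3.521}$ |
| **Theorem 1.3** | $\Omega(\sqrt w\,d^{3/2})$ | $d^{O(w)}$ | $d^{O(w)}$ |

### 1.2 Decomposition at rank $C\cdot d^{3/2}$ and above

Wein [Wei23] proved that low-degree polynomials fail on a variant of Problem 1.1 when $n\ge d^{3/2+\Omega(1)}$. For $\pm1$ components, Jha, Mazzali, and Xu [JMX26] recently reached rank $\sqrt w\,d^{3/2}/\mathrm{polylog}\,d$ in time $d^{w\cdot\mathrm{polylog}\,d}$. At $n=\Theta(d^{3/2})$ this is quasi-polynomial time, and to our knowledge no polynomial-time algorithm was known there.

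**Our results.** We remove the logarithms from both the rank and the exponent.

**Theorem 1.3** (Time–rank tradeoff without logarithms). *Let $w$ be an integer with $3\le w\le d^{1/200}$, and let $d\le n\le10^{-4}\sqrt w\,d^{3/2}$. There is a randomized algorithm that recovers all components in time $d^{O(w)}$, with error $\tilde O(\sqrt n/d)$ and probability $1-o(1)$. In particular, for every constant $C\ge1$, rank $C\cdot d^{3/2}$ can be handled in time $d^{O(C^2)}$.*

So polynomial-time decomposition has no sharp threshold at any constant multiple of $d^{3/2}$. Section 5 contains the proof. Both theorems are asymptotic, and we have not optimized their constants or powers of $\log d$. The result of [JMX26] also covers larger $w$ and order-4 tensors, which we do not treat.

### 1.3 Related work

Our "ladder step" is a decoupled form of a matrix from [GM15, DdLST22], and we apply it by rectangular matrix products as in [HSSS16]. Kivva and Potechin [KP20] also separate components by rounds of random signs, using different tools. Sample splitting and amplification by majority are standard.

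Wein [Wei23] used well-connected tensor networks of logarithmic size, with distinct edge labels, to estimate a component that is larger than the others. Li [Li25] gained an arbitrary constant factor for tensor PCA by summing over many networks of bounded width; see also Kothari and Xu [KX25]. Such sums are evaluated by color coding [AYZ95, HS17]. Section 5 follows this strategy, but it needs a different network and variance bound, because here the noise consists of the other components.

Rounding by singular value clipping and Gaussian contraction comes from [MSS16, SS17], and is also used in [HSS19, DdLST22]. Local convergence of tensor power iteration was studied in [AGJ15], and the test on $\mathbf T(x,x,x)$ appears in [GM15, HSSS16]. We prove the versions we need, since we use them above rank $d^{3/2}$.

## 2 Techniques

This section is informal, and the proofs do not rely on it.

**Coordinate splitting.** Restrict the components to a block of $m$ coordinates and rescale them, obtaining an $m\times n$ matrix $X$. Contracting two copies of $\mathbf T$ along this block inserts the Gram matrix $X^\top X$. Its mean is the identity, and disjoint blocks give independent Gram matrices. So a connected network with a new block on each edge is an unbiased estimator of a sum of rank-one terms, one per component.

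### 2.1 Decomposition in matrix-multiplication time

**Background.** A slice of $\mathbf T$ has the form $\sum_i\gamma_ix_iy_i^\top$ with Gaussian weights $\gamma_i$. If the components were orthogonal, multiplying slices would multiply their weights, and we could isolate components this way. In the overcomplete case each product creates cross terms with about $n/m$ times the energy (squared Frobenius norm) of the signal.

**Improvements.** We remove the cross terms after every product. A ladder step leaves cross terms with about $n^2/m^3$ times the energy of its input, and leaks only a fraction $n/m^2$ of that energy into the weights. The lasting damage from a product is therefore $(n/m)(n/m^2)=n^2/m^3$, which is small for $n\ll m^{3/2}$.

This lets us evaluate polynomials in the weights, including approximate indicators of their signs. We use the signs to hash the components into $\tilde O(n/m)$ groups of size much less than $m$. Each group is nearly orthonormal, so matrix-vector products finish the job. The expensive operations act on only $\tilde O(n/m)$ matrices and can be batched.

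### 2.2 Decomposition at rank $C\cdot d^{3/2}$ and above

**Background.** In a long ladder, each rung multiplies the variance by about $n^2/m^3$. This has two drawbacks: $m$ is smaller than $d$ by the number of blocks, and the factor must be less than one.

**Improvements.** Averaging over all assignments of blocks to edges replaces $m$ by $\Omega(d)$. Averaging also over permutations of the rungs within windows of length $w$ gains a factor $\Omega(w)$ per rung, because two random ladders rarely share a given rung. A ladder of length $O(w+\log d)$ then suffices, and dynamic programming computes both averages. Closing the ladder into a ring with six legs gives a sixth-order tensor with polynomially small relative error.

## 3 Preliminaries

**Conventions.** Throughout, $d$ is large and $d\le n\le d^{1.6}$. An event has *overwhelming probability* (w.ov.p.) if it fails with probability $d^{-\omega(1)}$. We write $\mathbb E[Z;\mathcal G]$ for $\mathbb E[Z\mathbf 1_{\mathcal G}]$. We count real arithmetic operations and charge $O(k^3)$ for a $k\times k$ singular value decomposition. Note that $\mathrm{MM}(k)=\Omega(kd^2)$ and $\mathrm{MM}(jk)=O(j\,\mathrm{MM}(k))$.

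**Linear algebra.** The spectral and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. The entrywise product is $\circ$, and $\mathrm{Dg}\,C$ is the diagonal part of $C$.

To *clip* a matrix is to replace each singular value $\sigma$ by $\min(\sigma,1)$. This multiplies the matrix on the left by a contraction. It is also the Frobenius projection onto the convex set $\{\|M\|\le1\}$, so it does not increase the Frobenius distance to any point of that set.

The *polar factor* $\bar U$ of a tall matrix $U$ of full rank replaces each singular value by $1$. It has orthonormal columns, and $E=U-\bar U$ has singular values $|\sigma-1|$. Therefore
$$\|E\|_F,\ \|E^\top E\|_F\le\|U^\top U-\mathrm{Id}\|_F.\tag{3.1}$$

**Blocks.** A *block* is a set of $m\le d$ coordinates. We identify it with the $m\times n$ matrix $X$ whose column $x_i$ is $\sqrt{d/m}$ times the restriction of $a_i$. Disjoint blocks are independent, with i.i.d. $\mathcal N(0,1/m)$ entries. The tensor $\mathbf T_{XYZ}=\sum_ix_i\otimes y_i\otimes z_i$ is a rescaled subtensor of the input.

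Write $\Gamma_X=X^\top X=\mathrm{Id}+W_X$ and $\nu=2/m$. Then $\mathbb EW=0$, and Wick's formula gives
$$\mathbb E\,\Gamma_{ij}\Gamma_{kl}=\delta_{ij}\delta_{kl}+\tfrac1m(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}).\tag{3.2}$$
So every linear map $\Phi$ satisfies $\mathbb E\|\Phi(W)\|_F^2\le\nu\sum_{i,j}\|\Phi(e_ie_j^\top)\|_F^2$. For a fixed $n\times n$ matrix $C$, this gives
$$\mathbb E\|WC\|_F^2\le\nu n\|C\|_F^2,\qquad\mathbb E\|\mathrm{Dg}(WC)\|_F^2\le\nu\|C\|_F^2,\qquad\mathbb E\|W\circ C\|_F^2\le\nu\|C\|_F^2,\tag{3.3}$$
and the same bounds hold for $CW$. For two disjoint blocks of size $m$, the three terms of $\Gamma\circ\Gamma'-\mathrm{Id}=\mathrm{Dg}\,W+\mathrm{Dg}\,W'+W\circ W'$ are uncorrelated. Since $\nu n\ge1$,
$$\mathbb E\|\Gamma\circ\Gamma'-\mathrm{Id}\|_F^2\le2\nu n+\nu^2n^2\le3\nu^2n^2.\tag{3.4}$$

**Concentration.** We use two standard bounds.

**Fact 3.1** [DS01, Theorem II.13]. *Let an $m\times s$ matrix have i.i.d. $\mathcal N(0,1/m)$ entries. With probability at least $1-2e^{-mt^2/2}$, all its singular values are within $\sqrt{s/m}+t$ of $1$.*

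**Fact 3.2** [Tro12, Theorem 1.5]. *Let $B_j$ be fixed $k\times k$ matrices with $\|\sum_jB_jB_j^\top\|,\|\sum_jB_j^\top B_j\|\le\sigma^2$. If the $g_j$ are independent standard Gaussians or uniform signs, then $\Pr(\|\sum_jg_jB_j\|\ge t)\le2ke^{-t^2/2\sigma^2}$.*

**Hints.** A *hint for $i$* on a block $X$ is a unit vector $\hat x\in\mathbb R^m$ with $\langle x_i,\hat x\rangle^2\ge0.99$. Both algorithms produce a list that contains hints, and then apply the following result, proved in Appendix A.

**Proposition 3.3** (From hints to components). *Fix $O(\log d)$ blocks, each of size at least $d^{0.95}$. There is a procedure that takes $\mathbf T$ and a list of $\ell$ unit vectors on these blocks and outputs unit vectors in $\mathbb R^d$. With overwhelming probability over $\mathbf T$, the following holds for every list:*

1. *The outputs are within $\tilde O(\sqrt n/d)$ of distinct components.*
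2. *Every component with a hint in the list is among these.*

*The running time is $\mathrm{poly}(\ell,d)$, and it is $\tilde O(\mathrm{MM}(\ell))$ if $\ell\le d^2$.*

## 4 Decomposition in matrix-multiplication time

In this section $n\le d^{3/2}/\log^{52}d$. Set
$$m=\lfloor d/\log^{18}d\rfloor,\qquad\delta=\log^{-2}d,\qquad L=\lceil\log_2n\rceil.$$
Let $R$ be the least odd integer above $\log^{14}d$. Let $p$ be the least integer with $n/2^p\le\delta^2m$, and let $q$ be the least odd integer with $2^{p+q}\ge n\log d$. Thus $p,q=O(\log d)$.

Reserve $p+q$ blocks of size one. They give independent vectors $\gamma_1,\dots,\gamma_{p+q}\sim\mathcal N(0,\mathrm{Id}_n)$, which the algorithm does not see. The *label* of $i$ is $\sigma(i)=(\operatorname{sign}\gamma_t(i))_t\in\{\pm\}^{p+q}$. For $u\in\{\pm\}^p$, the *group* $S_u$ consists of the $i$ whose label begins with $u$. All other blocks have size $m$, and a *new* block is one disjoint from all earlier blocks.

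The algorithm manipulates $m\times m$ matrices of the form $V=XCY^\top$. We say that $V$ *lies on* $(X,Y)$ and has *coefficient matrix* $C$. Coefficient matrices appear only in the analysis and are defined by the rules below. In every case $C$ is independent of $(X,Y)$.

**Ladder step.** Take new blocks $X',Y',Z$. Let $G_k$ and $G'_k$ be the $k$-th slices of $\mathbf T_{X'XZ}$ and $\mathbf T_{YY'Z}$ along $Z$. Replace $V$ by
$$\sum_kG_kVG'_k=\sum_{i,j}\langle z_i,z_j\rangle\,(x_i^\top Vy_j)\,x_i'y_j'^\top.$$
The result lies on $(X',Y')$ and has coefficient matrix $\Gamma_Z\circ(\Gamma_XC\Gamma_Y)$.

**Weighting by $\gamma$.** Let $\theta=\gamma/\log d$. Take a new block $\tilde X$ and multiply $V$ on the left by the rescaled slice $\sum_i\theta_i\tilde x_ix_i^\top$. The result lies on $(\tilde X,Y)$ and has coefficient matrix $\mathrm{diag}(\theta)\Gamma_XC$.

**Split by $\gamma$.** Obtain $V'$ from $V$ by $L$ ladder steps. Obtain $V''$ from $V$ by weighting and then $L$ ladder steps through the same new blocks. Return $\mathcal M^\pm V=(V'\pm V'')/2$.

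**Filter by $\gamma$.** Start with $V_0=V$ and $V_k=0$ for $k\ne0$. For $R$ rounds, update simultaneously for all $k$
$$V_k\leftarrow\mathcal M^-V_k+\mathcal M^+V_{k-1}.$$
The splits within a round share their new blocks. Return $\mathcal F^+V=\sum_{k>R/2}V_k$ and $\mathcal F^-V=\sum_{k<R/2}V_k$. We write $\mathcal F_t^\pm$ for the filter by $\gamma_t$.

> **Algorithm 4.1 (Hashing the components, one attempt).**
>
> 1. Contract $\mathbf T_{X_0ZZ'}$ with $\mathbf T_{Y_0ZZ'}$ along $Z,Z'$ to get $V_{\rm init}=X_0(\Gamma_Z\circ\Gamma_{Z'})Y_0^\top$.
> 2. For all $u\in\{\pm\}^p$, $t\in[q]$ and $b\in\{\pm\}$, compute
> $$V_{u,t,b}=\mathcal F^b_{p+t}\mathcal F_p^{u_p}\cdots\mathcal F_1^{u_1}V_{\rm init}.$$
> Filters in the same position of this product share their blocks of size $m$, so all results lie on one pair $(X,Y)$.
> 3. For each $u,t$, stack $V_{u,t,+}$ on $V_{u,t,-}$, transposing both first if $t$ is even. Clip this $2m\times m$ matrix and call its halves $B_{u,t,+}$ and $B_{u,t,-}$.
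> 4. Draw $z\sim\mathcal N(0,\mathrm{Id}_m)$. For each label $(u,v)\in\{\pm\}^{p+q}$, output the normalization of $P_{u,v}z$, where $P_{u,v}=B_{u,q,v_q}\cdots B_{u,1,v_1}$.

The analysis has three parts. Let $D_{u,t,b}$ be the diagonal indicator matrix of $\{i\in S_u:\sigma(i)_{p+t}=b\}$. Let $\mathcal G_0$ be the event that $|\gamma_t(i)|\le\log d$ for all $t,i$, which holds w.ov.p.

**Proposition 4.2** (Accuracy of the filters). *For each $t\in[q]$,*
$$\mathbb E\Big[\sum_{u,b}\|V_{u,t,b}-XD_{u,t,b}Y^\top\|_F^2;\ \mathcal G_0\Big]\le\delta^2n.$$

**Proposition 4.3** (Separating a group). *For each $i$, with probability $1-o(1)$, the output with label $\sigma(i)$ is a hint for $i$ on $X$.*

**Lemma 4.4** (Running time). *Algorithm 4.1 takes time $\tilde O(\mathrm{MM}(n))$. The outputs for one given $u$ can be computed in time $\tilde O(\mathrm{MM}(d))$.*

### 4.1 Proof of Theorem 1.2

An attempt uses $O(pRL)=O(\log^{16}d)$ blocks, so there is room for $2L$ attempts on disjoint coordinates. These attempts are independent. By Proposition 4.3, a given $i$ receives no hint with probability at most $2^{-2L}\le n^{-2}$. Take a union bound over $i$, and apply Proposition 3.3 to the $\tilde O(n)$ outputs.

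For a single component, run one attempt for one uniformly random $u$. In the full attempt, the expected number of $i$ for which the conclusion of Proposition 4.3 fails is $o(n)$. By a Chernoff bound, w.ov.p. every group has at least $n/2^{p+1}$ members. So with probability $1-o(1)$, the $2^q=\tilde O(d)$ outputs for $u$ contain a hint. Apply Proposition 3.3 to them. ∎

### 4.2 Accuracy of the filters: proof of Proposition 4.2

Let $\rho=\nu^3n^2$ and $\varepsilon^2=61L\rho$. Our parameters give $\nu\le\nu^2n\le\rho$ and $\varepsilon^2=O(\log^{-49}d)$. The following lemma is where the exponent $3/2$ enters.

**Lemma 4.5.** *Fix $C$ and $\theta\in[-1,1]^n$. Let $C_L$ be the coefficient matrix after one weighting and $L$ ladder steps. Then*
$$\mathbb E\|C_L-\mathrm{diag}(\theta)\,\mathrm{Dg}\,C\|_F^2\le\varepsilon^2\|C\|_F^2.$$
*Without the weighting, the same bound holds with $\mathrm{diag}(\theta)$ replaced by $\mathrm{Id}$.*

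*Proof.* First consider one ladder step $C'=\Gamma_Z\circ K$, where $K=\Gamma_XC\Gamma_Y$. Independence gives $\mathbb E\,\mathrm{Dg}\,C'=\mathrm{Dg}\,C$. Off the diagonal, $C'$ agrees with $W_Z\circ K$, so (3.3) gives
$$\mathbb E\|C'-\mathrm{Dg}\,C'\|_F^2\le\nu(1+\nu n)^2\|C\|_F^2\le4\rho\|C\|_F^2.\tag{4.1}$$
On the diagonal,
$$\mathrm{Dg}\,C'-\mathrm{Dg}\,C=\mathrm{Dg}(W_XC)+\mathrm{Dg}(CW_Y)+\mathrm{Dg}(W_XCW_Y)+W_Z\circ\mathrm{Dg}\,K.$$
These four terms are uncorrelated. By (3.3), their second moments are at most $\|C\|_F^2$ times $\nu$, $\nu$, $\nu^2n$ and $\nu(1+2\nu+\nu^2n)$, respectively. Hence
$$\mathbb E\|\mathrm{Dg}\,C'-\mathrm{Dg}\,C\|_F^2\le5\nu^2n\|C\|_F^2.\tag{4.2}$$

Now normalize $\|C\|_F=1$. Let $C_t$ be the coefficient matrix after the weighting and $t$ ladder steps, and put
$$\alpha_t=\mathbb E\|\mathrm{Dg}\,C_t-\mathrm{diag}(\theta)\mathrm{Dg}\,C\|_F^2,\qquad\beta_t=\mathbb E\|C_t-\mathrm{Dg}\,C_t\|_F^2,\qquad\tau_t=\mathbb E\|C_t\|_F^2.$$
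By (3.3), $\alpha_0\le\nu$ and $\tau_0\le2\nu n$. Both bounds also hold in the unweighted case. The sequence $\mathrm{Dg}\,C_t$ is a martingale with mean $\mathrm{diag}(\theta)\mathrm{Dg}\,C$. So (4.1) and (4.2) give
$$\alpha_{t+1}\le\alpha_t+5\nu^2n\,\tau_t,\qquad\beta_{t+1}\le4\rho\,\tau_t,\qquad\tau_t\le1+\alpha_t+\beta_t.$$

We claim that $\tau_t\le4+2^{1-t}\nu n$ for $t\le L$. If this holds up to some $t<L$, then
$$\alpha_{t+1}\le\nu+5\nu^2n(4L+4\nu n)\le41L\rho\le1.$$
Hence $\tau_{t+1}\le2+\tau_t/2$, which proves the claim. In particular $\tau_{L-1}\le5$, and so $\alpha_L+\beta_L\le41L\rho+20\rho\le\varepsilon^2$. ∎

We compose such estimates using the next lemma.

**Lemma 4.6.** *Let $\mathcal A_1,\dots,\mathcal A_r$ be independent random linear maps between Euclidean spaces. Suppose there are fixed linear contractions $A_j$ with $\mathbb E\|\mathcal A_jy-A_jy\|^2\le\eta^2\|y\|^2$ for all $y$. Let $\tilde y$ be independent of the maps, with $\mathbb E\|\tilde y-y\|^2\le\eta^2\|y\|^2$ for a fixed $y$. If $(r+1)\eta\le1$, then*
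$$\big(\mathbb E\|\mathcal A_r\cdots\mathcal A_1\tilde y-A_r\cdots A_1y\|^2\big)^{1/2}\le2(r+1)\eta\|y\|.$$

*Proof.* Let $e_j$ be the root mean square error after $j$ maps. By conditioning and Minkowski's inequality, $e_{j+1}\le e_j+\eta(\|y\|+e_j)$. Hence $e_r\le((1+\eta)^{r+1}-1)\|y\|$. ∎

*Proof of Proposition 4.2.* Condition on vectors $\gamma_t$ satisfying $\mathcal G_0$. Give tuples of coefficient matrices the norm $(\sum_k\|C_k\|_F^2)^{1/2}$. The action of a round on coefficient matrices does not involve the pair of blocks on which its output lies. So different rounds act by independent linear maps.

*One filter.* The ideal split sends $C$ to the pair $\mathrm{diag}(\frac{1\pm\theta}2)\mathrm{Dg}\,C$. By Lemma 4.5 and the parallelogram law, the actual split has total mean square error at most $\varepsilon^2\|C\|_F^2$. So one round has relative root mean square error at most $\sqrt2\,\varepsilon$.

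The ideal round deletes off-diagonal entries and convolves the sequence $(C_k(i,i))_k$ with the probability vector $(\frac{1-\theta_i}2,\frac{1+\theta_i}2)$. It is therefore a contraction. The final summation has norm at most $\sqrt R$. By Lemma 4.6, a filter has relative error $O(R^{3/2}\varepsilon)$ with respect to the ideal filter
$$C\mapsto\big(\mathrm{diag}(f^+)\mathrm{Dg}\,C,\ \mathrm{diag}(f^-)\mathrm{Dg}\,C\big),\qquad f_i^+=1-f_i^-=\Pr\big(\mathrm{Bin}(R,\tfrac{1+\theta_i}2)>\tfrac R2\big).$$

*All filters.* The ideal filter is also a contraction. By (3.4), the initial coefficient matrix has mean square distance at most $\varepsilon^2n$ from $\mathrm{Id}$. Fix $t$ and apply Lemma 4.6 to the $p+1$ layers of filters. The tuple $(C_{u,t,b})_{u,b}$ differs from its ideal value, in root mean square, by
$$O(pR^{3/2}\varepsilon)\sqrt n=O(\log^{-5/2}d)\sqrt n\le\tfrac12\delta\sqrt n.$$

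*Ideal filters versus indicators.* For each $i$, the $(i,i)$ entries of the ideal tuple form a probability distribution on pairs $(u,b)$. By Hoeffding's inequality, one filter gives weight at most $e^{-R\theta_i^2/2}$ to the wrong sign. The expectation of this bound over $\gamma(i)$ is $(1+R/\log^2d)^{-1/2}\le\log^{-6}d$.

A distribution with mass $1-s$ on a point is within squared distance $2s$ of that point mass. So the expected squared distance from the ideal tuple to $(D_{u,t,b})_{u,b}$, on $\mathcal G_0$, is at most $2(p+1)n\log^{-6}d\le\delta^2n/4$.

Minkowski's inequality now gives $\mathbb E[\sum_{u,b}\|C_{u,t,b}-D_{u,t,b}\|_F^2;\mathcal G_0]\le\delta^2n$. Finally, $X$ and $Y$ are independent of these matrices and of $\mathcal G_0$, and $\mathbb E\|XEY^\top\|_F^2=\|E\|_F^2$ for every fixed $E$. ∎

### 4.3 Separating a group: proof of Proposition 4.3

Let $X_u,Y_u$ consist of the columns of $X,Y$ indexed by $S_u$. Let $\mathcal G$ be the event that $\mathcal G_0$ holds and that, for all $u$,
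$$|S_u|\le2\delta^2m,\qquad\|X_u-\bar X_u\|\le2\delta,\qquad\|Y_u-\bar Y_u\|\le2\delta.$$
It holds w.ov.p. by a Chernoff bound and Fact 3.1. Write $\bar x_i,\bar y_i$ for the columns of the polar factors $\bar X_u,\bar Y_u$.

Restrict $D_{u,t,b}$ to $S_u$. Let $\bar B_{u,t,b}=\bar X_uD_{u,t,b}\bar Y_u^\top$ for odd $t$, and let it be the transpose of this matrix for even $t$. On $\mathcal G$,
$$\|X_uD_{u,t,b}Y_u^\top-\bar X_uD_{u,t,b}\bar Y_u^\top\|_F\le5\delta\|D_{u,t,b}\|_F.$$
The stack of $\bar B_{u,t,+}$ and $\bar B_{u,t,-}$ has norm at most $1$, so clipping does not increase the distance to it. Since $\sum_{u,b}\|D_{u,t,b}\|_F^2=n$, Proposition 4.2 gives
$$\mathbb E\Big[\sum_{u,b}\|B_{u,t,b}-\bar B_{u,t,b}\|_F^2;\ \mathcal G\Big]\le36\delta^2n.\tag{4.3}$$

Because $q$ is odd, the ideal products are
$$\bar P_{u,v}=\bar B_{u,q,v_q}\cdots\bar B_{u,1,v_1}=\sum_{i:\,\sigma(i)=(u,v)}\bar x_i\bar y_i^\top.$$
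Suppress $u$ and telescope:
$$P_v-\bar P_v=\sum_{t=1}^q(B_{q,v_q}\cdots B_{t+1,v_{t+1}})(B_{t,v_t}-\bar B_{t,v_t})\,Q_{v_{<t}},\qquad Q_{v_{<t}}=\bar B_{t-1,v_{t-1}}\cdots\bar B_{1,v_1}.$$
Sum the squared Frobenius norm of the $t$-th term over $v$. The left factors can be dropped, because clipping ensures $\sum_bB_{s,b}^\top B_{s,b}\preceq\mathrm{Id}$. The right factor can be dropped, because $\sum_{v_{<t}}Q_{v_{<t}}Q_{v_{<t}}^\top$ is an orthogonal projector. What remains is $\sum_b\|B_{t,b}-\bar B_{t,b}\|_F^2$. So Minkowski's inequality and (4.3) give
$$\mathbb E\Big[\sum_{u,v}\|P_{u,v}-\bar P_{u,v}\|_F^2;\ \mathcal G\Big]\le36q^2\delta^2n=o(n).$$

Let $\mathcal E_i$ be the event that $\mathcal G$ holds and no other component has label $\sigma(i)$. Since $n/2^{p+q}\le1/\log d$, it has probability $1-o(1)$. The components for which $\mathcal E_i$ holds have distinct labels. By symmetry among the components,
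$$\mathbb E\big[\|(P_{\sigma(i)}-\bar P_{\sigma(i)})z\|^2;\ \mathcal E_i\big]=o(1).$$
On $\mathcal E_i$ we have $\bar P_{\sigma(i)}z=\langle\bar y_i,z\rangle\bar x_i$. The scalar $\langle\bar y_i,z\rangle$ is a standard Gaussian, and $\|\bar x_i-x_i\|\le2\delta$. So with probability $1-o(1)$, the normalized output is within $o(1)$ of $\pm x_i$. ∎

### 4.4 Running time: proof of Lemma 4.4

Consider a ladder step applied to $r$ matrices with shared blocks. All the products $G_kV$ come from multiplying an $m^2\times m$ matrix by an $m\times rm$ matrix. After rearranging entries, all the sums $\sum_k(G_kV)G_k'$ come from multiplying an $rm\times m^2$ matrix by an $m^2\times m$ matrix. The cost is $O(\mathrm{MM}(rm))$, which also bounds the cost of weighting and of step 1.

Step 2 consists of $\mathrm{polylog}\,d$ such batches, each with $r=\tilde O(2^p)=\tilde O(n/m)$. Step 3 costs $O(2^pqm^3)=\tilde O(nd^2)$. In step 4 we traverse the binary tree of prefixes of $v$ and never form $P_{u,v}$. This takes $O(2^{p+q})$ matrix-vector products, at total cost $\tilde O(nd^2)$.

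For a single $u$, we have $r=\tilde O(1)$, and steps 3 and 4 cost $\tilde O(d^3)$. ∎

## 5 Decomposition at rank $C\cdot d^{3/2}$ and above

Let $w$ and $n$ be as in Theorem 1.3. By Theorem 1.2 we may assume $n\ge d^{1.4}$. Let $N$ be the least multiple of $6w$ with $N/6\ge3\log_2d+18$. Thus $N=O(w+\log d)$.

**The network.** Take two cycles, called *rails*. The bottom rail has vertices $q_1,\dots,q_N$ in order. The top rail has vertices $p_1,\dots,p_N$ in order, together with six *leg vertices* $v_1,\dots,v_6$, where $v_s$ is inserted just after $p_{sN/6}$.

Divide $[N]$ into consecutive *windows* of length $w$. For a permutation $\pi$ of $[N]$ that preserves each window, add the *rungs* $p_tq_{\pi(t)}$ to obtain a graph $H_\pi$. Every vertex has three *ports*: two rail ports, and a third that is either a rung port or a dangling *leg*. The vertices, ports and rail edges do not depend on $\pi$.

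**Its value.** Reserve $2N+6$ rail blocks and $N$ rung blocks, each of size $\mu=\lfloor d/(20(3N+6))\rfloor$. Also reserve six leg blocks $X^1,\dots,X^6$ of size $m=\lfloor d/120\rfloor$. These blocks are disjoint and occupy at most $d/10$ coordinates.

A *coloring* $\chi$ maps rail edges bijectively to rail blocks, and rungs bijectively to rung blocks. Place at each vertex the subtensor of $\mathbf T$ on its three blocks, and contract along all edges. The result is
$$\mathbf Y_{\pi,\chi}=\sum_{\ell:V(H_\pi)\to[n]}\ \prod_{uv\in E(H_\pi)}(\Gamma_{\chi(uv)})_{\ell(u)\ell(v)}\cdot x^1_{\ell(v_1)}\otimes\cdots\otimes x^6_{\ell(v_6)}.$$
Let $\mathbf Y$ be the average of $\mathbf Y_{\pi,\chi}$ over all $\pi$ and $\chi$. It is our estimate of $\mathbf S=\sum_ix_i^1\otimes\cdots\otimes x_i^6$.

> **Algorithm 5.1 (Averaged ladders, one attempt).**
>
> 1. Compute $\mathbf Y$. Pair its modes as $(1,2),(3,4),(5,6)$ to view it as a 3-tensor over $\mathbb R^{m^2}$.
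> 2. Clip its flattening along the first mode, and then its flattening along the second. Call the result $\hat{\mathbf Y}$.
> 3. Repeat $d^{c}$ times, for a large absolute constant $c$. Draw $g\sim\mathcal N(0,\mathrm{Id}_{m^2})$, and reshape the top left singular vector of $\hat{\mathbf Y}(\cdot,\cdot,g)$ into an $m\times m$ matrix. Output the top left singular vector of that matrix.

**Proposition 5.2** (Variance of the network). $\mathbb E\|\mathbf Y-\mathbf S\|_F^2\le d^{1.2}$.

**Proposition 5.3** (Rounding). *For each $i$, with probability $1-O(d^{-0.2})$, Algorithm 5.1 outputs a hint for $i$ on $X^1$.*

**Lemma 5.4** (Running time). *Algorithm 5.1 takes time $d^{O(w)}$.*

### 5.1 Proof of Theorem 1.3

Run ten attempts on disjoint coordinates. They are independent, so by Proposition 5.3 some component lacks a hint with probability $O(nd^{-2})=o(1)$. Apply Proposition 3.3 to the combined list. Lemma 5.4 bounds the time. For the last assertion of the theorem, take $w=\lceil10^8C^2\rceil$. ∎

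### 5.2 Variance of the network: proof of Proposition 5.2

Put $\kappa=N\mu/e$ and $\lambda=n/\kappa^{3/2}$. Then $d/200\le\kappa\le d$, and the hypothesis on $n$ gives
$$\lambda\sqrt{e/w}\le\tfrac12.\tag{5.1}$$

Take two networks $H=H_\pi$ and $H'=H_{\pi'}$, on disjoint copies $V,V'$ of the vertex set. A *gluing* $\phi$ is an injective map from a set of ports of $H$ to ports of $H'$ with the following properties:

- Its domain consists of the six legs and both ports of each edge in some set $F$.
- It sends each leg to the corresponding leg.
- It sends the two ports of each edge of $F$ to the two ports of an edge of the same type, rail or rung.

Ports and edges in the domain or image are called *glued*. Put $k(\phi)=|F|$, and call $\phi$ *trivial* if $F=\emptyset$.

Form a graph on $V\sqcup V'$ by keeping the unglued edges of $H$ and $H'$, and joining the vertex of each glued port to the vertex of its image. Its connected components are the *classes* of $\phi$. Let $c(\phi)$ be their number.

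**Lemma 5.5.** *For independent uniform $\pi$ and $\pi'$,*
$$\mathbb E\|\mathbf Y-\mathbf S\|_F^2\le\mathbb E_{\pi,\pi'}\sum_{\phi\text{ nontrivial}}n^{c(\phi)}\kappa^{-k(\phi)}.$$

*Proof.* The graph $H_\pi$ is connected, and its Gram matrices are independent with mean $\mathrm{Id}$. So the expectation of $\mathbf Y$ given the leg blocks is $\mathbf S$. Also $\mathbb E\|\mathbf S\|_F^2=n$. The left side therefore equals $\mathbb E\|\mathbf Y\|_F^2-n$.

Expand $\mathbb E\langle\mathbf Y_{\pi,\chi},\mathbf Y_{\pi',\chi'}\rangle$ as a sum over pairs $\ell,\ell'$. The leg blocks force $\ell(v_s)=\ell'(v_s)$. Every other block occurs on exactly one edge of $H$ and one edge of $H'$, and contributes the three terms of (3.2). The first term leaves both edges unglued. The other two glue them, in the two possible orientations, with weight $1/\mu$.

The expectation is thus the sum of $n^{c(\phi)}\mu^{-k(\phi)}$ over the gluings that pair only edges of equal color. Suppose $\phi$ glues $k_1$ rail edges and $k_2$ rungs. Random colorings satisfy this condition with probability
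$$\frac1{(2N+6)_{k_1}(N)_{k_2}}\le(e/N)^{k_1+k_2},$$
because falling factorials obey $(a)_k=\binom akk!\ge(a/e)^k$. The trivial gluing contributes exactly $n$. ∎

For $A\subseteq V$, let $\partial(A)$ be the number of legs in $A$ plus the number of edges leaving $A$.

**Lemma 5.6.** *A single vertex has $\partial(A)=3$, and every larger set has $\partial(A)\ge4$. If $A$ lies within one rail, then $\partial(A)\ge|A|$.*

*Proof.* If $A$ lies within one rail, the third port of each of its vertices counts. Unless $A$ is the whole rail, at least two rail edges count as well. This settles all such sets.

Suppose $A$ meets both rails. If it contains neither, then at least four rail edges leave it. If it contains the top rail, it has six legs. If it contains the bottom rail, consider a leg vertex $v$ and the next vertex $v^+$ on the top rail. One of three things counts: the leg at $v$, the edge $vv^+$, or the rung at $v^+$. So $\partial(A)\ge6$. ∎

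For a class $K$, let $h(K)$ be the number of glued ports in $K\cap V$. It equals the number in $K\cap V'$. Every edge leaving $K\cap V$ is glued, so $h(K)\ge\partial(K\cap V)$, and similarly for $V'$. By Lemma 5.6, every class meets both sides and has $h(K)\ge3$.

A class with $h(K)=3$ consists of one vertex on each side, with all ports glued. Call such a class a *twin*, and let $M\subseteq V$ be the set of vertices of $H$ that lie in twins. Call all other classes *large*. Define the *excess* of $\phi$ by
$$s=\sum_K(h(K)-3).$$
There are at most $s$ large classes, and their values of $h$ sum to at most $4s$. Since $\sum_Kh(K)=2k(\phi)+6$ and $\lambda\le\sqrt w$,
$$n^{c(\phi)}\kappa^{-k(\phi)}=\kappa^3\lambda^{c(\phi)}\kappa^{-s/2}\le\kappa^3\lambda^{|M|}(w/\kappa)^{s/2}.\tag{5.2}$$

The next lemma is the reason for closing the ladder into a ring and spacing out its legs.

**Lemma 5.7.** *A nontrivial gluing with $s\le3$ has $|M|\ge N/6-18$.*

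*Proof.* Suppose $s\le3$ and $|M|<N/6-18$. We show that the gluing is trivial.

There are at most three large classes, each with $h\le6$. Call a class *wide* if it meets both rails of $H$. By Lemma 5.6, a large class that is not wide has at most six vertices in $V$. So the set $M^+$ of vertices of $H$ outside wide classes has fewer than $N/6$ elements. Hence the number $j$ of wide classes is at least one, and an arc of the top rail inside $M^+$ contains at most one leg vertex.

On each rail, list the vertices outside $M^+$ in cyclic order. Call a consecutive pair a *break* if its two vertices lie in different classes or are separated by a nonempty arc of $M^+$. Each break supplies two glued rail ports in wide classes, and different breaks supply different ports.

Let the top and bottom rails have $\beta$ and $\beta'$ breaks. At most $\beta$ leg vertices lie in $M^+$, so
$$\sum_{K\text{ wide}}h(K)\ge2\beta+2\beta'+(6-\beta)=6+\beta+2\beta'.$$
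If $j\ge2$, then $\beta,\beta'\ge j$, since each wide class meets each rail. This gives $s\ge(6+3j)-3j=6$, a contradiction.

So $j=1$, and $h\le6$ forces $\beta=\beta'=0$. Then the wide class contains all of $V$, and its only glued ports are the six legs. ∎

It remains to count gluings. Call a glued port of $H$ *marked* if its vertex is not in $M$. Fix one rail port on each rail of $H$, called its *root*. The *signature* of $\phi$ records:

- all marked ports, with their images;
- for each root, its image or the fact that it is unglued.

Let $\Lambda=6N+19$, which is one more than the number of ports. A gluing of excess $s$ has at most $4s$ marked ports. So all gluings of excess $s$, over all $\pi,\pi'$, have at most $\Lambda^{8s+2}$ different signatures.

**Lemma 5.8.** *A signature determines $\phi$ and $M$, without knowledge of $\pi$ or $\pi'$. The probability that $(H_\pi,H_{\pi'})$ has a gluing with a given signature is at most $w^3(e/w)^{|M|/2}$.*

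*Proof.* Walk around each rail from its root. We show that for each port we can decide whether it is glued, and find its image if so.

When we cross a rail edge, the next port is glued exactly when the current one is. Its image is then the other end of the image rail edge, which does not depend on $\pi'$.

When we enter a vertex, it lies in $M$ exactly when the entry port is glued and unmarked. In that case the image of the entry port identifies its twin, and the other two ports go to the remaining ports of the same types. Otherwise the glued ports of the vertex are exactly its marked ports, whose images are recorded. This proves the first claim.

Now fix $\pi$. Every vertex of $M$ other than a leg vertex has a glued rung, so the number $r$ of glued rungs is at least $(|M|-6)/2$. Their images prescribe $r$ distinct rungs of $H_{\pi'}$. If $r_a$ of these have their top end in window $a$, then all are present with probability at most $\prod_a1/(w)_{r_a}\le(e/w)^r$. Since $w\ge3$, this is at most $w^3(e/w)^{|M|/2}$. ∎

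*Proof of Proposition 5.2.* Group the sum in Lemma 5.5 by excess and signature. By (5.1), (5.2) and Lemma 5.8, one signature at excess $s$ contributes at most
$$\kappa^3w^3\,2^{-|M|}(w/\kappa)^{s/2}.$$
For $s\le3$, Lemma 5.7 gives $2^{-|M|}\le d^{-3}$. Let $\xi=\Lambda^8\sqrt{w/\kappa}$. Since $w,\Lambda=O(d^{1/200})$, we have $\xi\le1/2$. The total is at most
$$\kappa^3w^3\Lambda^2\Big(4d^{-3}+\sum_{s\ge4}\xi^s\Big)\le4w^3\Lambda^2+2\kappa w^5\Lambda^{34}=O(d^{1+39/200})\le d^{1.2}.\qquad∎$$

### 5.3 Rounding: proof of Proposition 5.3

We work on the event that all columns of the leg blocks have norm $1\pm o(1)$, which holds w.ov.p. All expectations below are restricted to this event.

*Passing to an orthogonal tensor.* For $a=1,2,3$, let $U_a$ have columns $u_i^a=x_i^{2a-1}\otimes x_i^{2a}$. Let $\bar u_i^a$ be the columns of its polar factor, and put $e_i^a=u_i^a-\bar u_i^a$. Then $\|e_i^a\|\le3$. By (3.4), the quantity $\Delta^2=\sum_a\|U_a^\top U_a-\mathrm{Id}\|_F^2$ has expectation $O(n^2/d^2)$.

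Let $\bar{\mathbf S}=\sum_i\bar u_i^1\otimes\bar u_i^2\otimes\bar u_i^3$. Substituting $u=\bar u+e$ writes $\mathbf S-\bar{\mathbf S}$ as a sum of seven tensors. Six of them have an orthonormal factor, so their summands are orthogonal, and by (3.1) each has norm at most $3\Delta$. The seventh has squared norm
$$\sum_{i,j}\prod_a\langle e_i^a,e_j^a\rangle\le9\Delta^2,$$
by Cauchy–Schwarz and (3.1). Proposition 5.2 and $d^{1.4}\le n\le d^{1.6}$ now give $\mathbb E\|\mathbf Y-\bar{\mathbf S}\|_F^2=O(d^{-0.2}n)$.

*Clipping.* Each flattening of $\bar{\mathbf S}$ has norm $1$, so $\|\hat{\mathbf Y}-\bar{\mathbf S}\|_F\le\|\mathbf Y-\bar{\mathbf S}\|_F$. The second clipping applies a contraction in the second mode, so it preserves the bound achieved by the first. Thus the slices $\hat Y_k$ along the third mode, in any orthonormal basis, satisfy
$$\sum_k\hat Y_k\hat Y_k^\top\preceq\mathrm{Id},\qquad\sum_k\hat Y_k^\top\hat Y_k\preceq\mathrm{Id}.\tag{5.3}$$

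Let $\eta$ be a small absolute constant. Call $i$ *good* if $\|e_i^1\|\le\eta$ and $\|(\hat{\mathbf Y}-\bar{\mathbf S})(\cdot,\cdot,\bar u_i^3)\|_F\le\eta$. By (3.1) and Bessel's inequality, at most $(\Delta^2+\|\hat{\mathbf Y}-\bar{\mathbf S}\|_F^2)/\eta^2$ indices are not good. By symmetry, each $i$ is good with probability $1-O(d^{-0.2})$.

*Contraction.* Fix a good $i$ and write $g=t\bar u_i^3+g^\perp$, where $t\sim\mathcal N(0,1)$ is independent of $g^\perp$. By (5.3) and Fact 3.2, $\|\hat{\mathbf Y}(\cdot,\cdot,g^\perp)\|\le3\sqrt{\log d}$ with probability at least $1/2$. Also $t\ge3\sqrt{\log d}/\eta$ with probability at least $d^{-5/\eta^2}$. If $c\ge1+5/\eta^2$, then w.ov.p. both events occur in some repetition. In that repetition,
$$\big\|t^{-1}\hat{\mathbf Y}(\cdot,\cdot,g)-\bar u_i^1(\bar u_i^2)^\top\big\|\le2\eta.$$
So the top left singular vector is within $O(\eta)$ of $\pm\bar u_i^1$, and its reshaping is within $O(\eta)$ of $\pm x_i^1(x_i^2)^\top$. The output is then within $O(\eta)$ of $\pm x_i^1$. For small enough $\eta$ it is a hint. ∎

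### 5.4 Running time: proof of Lemma 5.4

Steps 2 and 3 take polynomial time. For step 1, process the windows in order, attaching each leg vertex to the window before it. No rung joins different windows, so at most four rail edges connect the processed part to the rest.

Keep a table indexed by:

- the set of blocks already used;
- the blocks on the open rail edges;
- the coordinates on the open rail edges and on the legs already passed.

Each entry is the sum of the partial contractions over all consistent partial choices of $\pi$ and $\chi$. The table has $2^{3N+6}d^{O(1)}$ entries.

To add a window, enumerate its $w!$ matchings, the assignments of distinct unused blocks of the right types to its $O(w)$ new edges, and the coordinates on those edges. This costs $d^{O(w)}$ per entry. The last window closes both rails, and we then divide by the number of pairs $(\pi,\chi)$. Since $N=O(w+\log d)$, the total time is $d^{O(w)}$. ∎

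## Appendix A. From hints to components

Let $k=\lceil d^{0.9}\rceil$, $\zeta=\sqrt n\log^3d/d$ and $\hat a_i=a_i/\|a_i\|$. Let $A$ be the matrix with columns $a_i$, and let $\mathbf T_{-i}=\mathbf T-a_i^{\otimes3}$.

**Lemma A.1.** *The following hold w.ov.p.*

1. *Any $k$ columns of $A$, or of one of the blocks fixed in Proposition 3.3, form a matrix with all singular values $1\pm o(1)$.*
2. *For all $i$, we have $|\|a_i\|-1|\le\zeta$ and $\|\mathbf T_{-i}(\hat a_i,\cdot,\cdot)\|\le\zeta$.*
3. *For every unit $x$ there is a set $S$ of $k$ indices, containing all $j$ with $\langle a_j,x\rangle^2>3/k$, such that*
$$\Big\|\mathbf T(x,x,\cdot)-\sum_{j\in S}\langle a_j,x\rangle^2a_j\Big\|\le d^{-0.09}.$$

*Proof.* Item 1 follows from Fact 3.1 with $t=d^{-0.02}$ and a union bound over at most $n^k$ sets. Fact 3.1 also gives $\|A\|^2\le9n/d$ and the bound on $\|a_i\|$. Gaussian tails give $\langle a_j,\hat a_i\rangle^2\le\log^2d/d$ for all $j\ne i$.

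These events are unchanged when any $a_j$ is negated. Condition on the $a_j$ up to sign, with these events holding. The signs remain independent and uniform.

The matrix $\sum_{j\ne i}\langle a_j,\hat a_i\rangle a_ja_j^\top$ is then a Rademacher series with variance parameter at most $(2\log^2d/d)\|A\|^2\le18n\log^2d/d^2$. Fact 3.2 gives item 2.

For item 3, fix unit vectors $x,y$. Let $S(x)$ index the $k$ largest values of $\langle a_j,x\rangle^2$. This set does not depend on the signs. By item 1, every $j\notin S(x)$ has $\langle a_j,x\rangle^2\le2/k$. So
$$\sum_{j\notin S(x)}\langle a_j,x\rangle^2\langle a_j,y\rangle$$
is a Rademacher sum with variance at most $4\|A\|^2/k^2\le36d^{-1.2}$. Its absolute value exceeds $d^{-0.09}/2$ with probability $e^{-\Omega(d^{1.02})}$.

Take a union bound over all pairs from a $d^{-3}$-net of the sphere, which has $e^{O(d\log d)}$ points. For arbitrary $x$, use the set $S(x')$ of the nearest net point $x'$. Moving $x$ and $y$ to the net changes the sum by $O(nd^{-3})$, and changes each $\langle a_j,x\rangle^2$ by $O(d^{-3})$. ∎

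*Proof of Proposition 3.3.* A *power step* replaces $x$ by the normalization of $\mathbf T(x,x,\cdot)$, and discards $x$ if that vector is zero. The procedure is as follows.

1. Pad each vector with zeros to lie in $\mathbb R^d$, and apply $1+\lceil\log_2d\rceil$ power steps.
2. Keep the vectors with $\mathbf T(x,x,x)\ge0.999$, and apply $\lceil\log_2d\rceil$ more power steps to them.
3. Greedily select a maximal subset with pairwise inner products below $1/2$.

A power step on the whole list multiplies a $d\times d^2$ matrix by a $d^2\times\ell$ matrix. The last step needs the Gram matrix of the list. This gives the stated running times.

Assume the conclusions of Lemma A.1. We use the fact that for a unit vector $a$ and $\alpha>0$, the normalization of $\alpha a+e$ is within $2\|e\|/\alpha$ of $a$.

*Convergence.* Items 1 and 3 give $\|\mathbf T(h,h,\cdot)\|\le(1+o(1))\|h\|^2$ for all $h$. Hence $\|\mathbf T_{-i}(h,h,\cdot)\|\le3\|h\|^2$. Let $x=\hat a_i+h$ be a unit vector with $\|h\|\le0.05$. Then
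$$\mathbf T(x,x,\cdot)=\langle a_i,x\rangle^2a_i+\mathbf T_{-i}(\hat a_i,\hat a_i+2h,\cdot)+\mathbf T_{-i}(h,h,\cdot).$$
The first term is $\alpha\hat a_i$ with $\alpha\ge0.9$. The other two have total norm at most $2\zeta+3\|h\|^2$. So after a power step the distance to $\hat a_i$ is at most $5\zeta+\|h\|/2$. After $\lceil\log_2d\rceil$ steps it is at most $11\zeta$, and the same identity then gives $\mathbf T(x,x,x)=1-o(1)$.

*Hints survive.* Let $x$ be the padding of a hint $\hat x$ for $i$, on a block of size $m\ge d^{0.95}$. Put $c_j=\langle x_j,\hat x\rangle^2=\frac dm\langle a_j,x\rangle^2$. The set $S$ of item 3 contains $i$, and
$$\Big\|\tfrac dm\mathbf T(x,x,\cdot)-\sum_{j\in S}c_ja_j\Big\|\le d^{-0.04}.$$
By item 1, $\sum_{j\in S}c_j\le1+o(1)$, while $c_i\ge0.99$. So $\frac dm\mathbf T(x,x,\cdot)$ is within $0.01+o(1)$ of $c_ia_i$. The first power step therefore lands within $0.05$ of $\hat a_i$. By the convergence argument, the vector passes the test in step 2.

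*Survivors are accurate.* By items 1 and 3, every unit $x$ satisfies
$$\mathbf T(x,x,x)\le\max\big(0,\max_j\langle\hat a_j,x\rangle\big)+o(1).$$
So a vector that passes the test is within $\sqrt{0.002+o(1)}<0.05$ of some $\hat a_j$. After the remaining power steps it is within $12\zeta$ of $a_j$.

Distinct components have inner product $o(1)$ by item 1. Hence step 3 keeps exactly one vector for each component that is represented among the survivors. ∎
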